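\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{prob}{Open problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\ceq}{\coloneqq}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Geo}{\mathrm{Geo}}
\newcommand{\Exc}{\mathrm{Exc}}
\renewcommand{\Re}{\operatorname{Re}}
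\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Failure of local uniqueness of geodesics in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether short arcs of sub-Riemannian minimizing geodesics are determined by their endpoints. We construct a Carnot group with a real-analytic minimizing geodesic for which this fails on every arc. At each time a continuum of minimizing geodesics branches off the curve, and they rejoin it as soon as we wish. In particular, the minimizing geodesics between two points of a Carnot group can form an infinite-dimensional space. In the opposite direction, in a complete real-analytic manifold the Baire-generic minimizing geodesic between two given points is locally unique on an open dense set of times.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

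Let $(M,\Delta,g)$ be a sub-Riemannian manifold, so that $M$ is connected, $\Delta\subset TM$ is a bracket-generating distribution and $g$ is a metric on $\Delta$. Absolutely continuous curves tangent to $\Delta$ are called \emph{horizontal}, and the distance $d(p,q)$ is the infimum of the lengths of those joining $p$ to $q$. A \emph{minimizing geodesic} is a horizontal curve of unit speed that attains this infimum. We write $\Geo(p,q)$ for the set of minimizing geodesics $[0,d(p,q)]\to M$ from $p$ to $q$, with the uniform distance. The model spaces of the theory are the \emph{Carnot groups}: simply connected nilpotent Lie groups with a stratified Lie algebra, whose first layer carries a scalar product and is extended by left translations.

A minimizing geodesic is normal or abnormal, see \cite[Ch.\ 4]{ABB}. Normal geodesics solve a Hamiltonian equation and behave locally like Riemannian ones. Montgomery \cite{Mon} discovered minimizing geodesics that are \emph{strictly abnormal}, that is, not normal. Since then, a basic task has been to decide which local properties of Riemannian geodesics survive for these curves. The three main ones are smoothness, absence of branching, and uniqueness of short arcs. This paper is about the third.

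\subsection{The regularity and branching problems}
Minimizing geodesics have no corners \cite{HL}, and in real-analytic manifolds they are real-analytic on an open dense set of times \cite{Sus}. The first non-smooth example was found in \cite{notall}. Rossi, Schiavoni Piazza and Socionovo \cite{RSS}, whose work is our starting point, obtained a singularity at an interior point, also in Carnot groups. Geodesics that are not $C^2$, and then geodesics whose velocity has an arbitrarily small H\"older exponent, appeared in \cite{CLN1,CLN2}. We refer to \cite{LL} for general Besov estimates and for an account of the recent examples that are not $C^1$, the first of which is due to Wang and Zelenko.

Branching was discovered by Mietton and Rizzi \cite{MR}, for normal geodesics of smooth structures. The examples of \cite{RSS} are the first real-analytic ones, and the first in Carnot groups: a geodesic splits once into two. In the smooth category, Rizzi, Sigalotti and Tedesco \cite{RST} found continuous families of strictly abnormal branches, and geodesics with countably many branching times. A one-parameter branching at a single time, in Carnot groups of rank two, is stated in \cite[Thm.\ C]{CLN2}.

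\subsection{The uniqueness problem}
We say that a minimizing geodesic is \emph{locally unique} at a time $t$ if its restriction to some closed interval that is a neighborhood of $t$ in its domain is the only minimizing geodesic between the endpoints of that restriction. This holds at all times for normal geodesics \cite[Ch.\ 4]{ABB}, for the regular abnormal geodesics of Liu and Sussmann \cite{LS}, and under the strong Legendre condition of \cite{Boa}. It also holds at all interior times whenever geodesics do not branch. It is the reason why one expects a geodesic to stop minimizing once it meets a second minimizer issued from the same point.

Branching does not by itself contradict local uniqueness, because the branches need not meet again. Moreover, in the branching examples above the bad times are exceptional, and Sussmann's theorem suggests that in the real-analytic case nothing unusual happens on an open dense set of times. This leads to two questions. Is a minimizing geodesic locally unique at least at some time? Do the minimizing geodesics between two points depend on finitely many parameters, as the solutions of a geodesic equation would?

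\subsection{The main results}
Both answers are negative, even in Carnot groups and even along a real-analytic curve.

\begin{theorem}\label{thm:main}
There exist a Carnot group $G$ and a real-analytic minimizing geodesic $\g:[0,L_0]\to G$, with $L_0>0$, which is not locally unique at any time. More precisely, for all $0\le s<t\le L_0$ there is a continuous family $(\g_\sigma)_{\sigma\in[0,1]}$ of minimizing geodesics $[0,L_0]\to G$ such that:
\begin{enumerate}[(i)]
\item $\g_0=\g$, and every $\g_\sigma$ coincides with $\g$ outside $(s,t)$;
\item if $\sigma\ne\sigma'$, then $\g_\sigma$ and $\g_{\sigma'}$ do not coincide on any right neighborhood of $s$.
\end{enumerate}
\end{theorem}

Thus $\g$ branches into a continuum at every interior time, and all its arcs are strictly abnormal. Every point $\g(t)$ with $t>0$ is reached from $\g(0)$ by uncountably many minimizers, and yet $\g$ keeps minimizing. Since the modifications can be made independently on disjoint intervals, we also answer the second question.

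\begin{theorem}\label{thm:cube}
For all $0\le s<t\le L_0$, the space $\Geo(\g(s),\g(t))$ contains a homeomorphic copy of the Hilbert cube $[0,1]^\N$. In particular, it has infinite topological dimension.
\end{theorem}

Therefore the minimizing geodesics of a Carnot group cannot in general be labelled, continuously and injectively, by finitely many parameters such as a covector or a finite jet. To our knowledge, the phenomena in Theorems \ref{thm:main} and \ref{thm:cube} were not known in any smooth sub-Riemannian manifold.

One may ask whether all the geodesics between two points can behave like $\g$. Combining Sussmann's theorem with a category argument, we show that they cannot.

\begin{theorem}\label{thm:generic}
Let $M$ be a complete real-analytic sub-Riemannian manifold and let $p\neq q$. There is a residual subset of $\Geo(p,q)$ whose elements are locally unique on an open dense set of times.
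\end{theorem}

\subsection{Further directions}
The rank and the step of $G$ are very large, and we have not tried to reduce them. The proof uses many horizontal directions, and it uses that $G$ is a small quotient of a free Carnot group. We leave the following question open.

\begin{prob}
Is every minimizing geodesic of a Carnot group of rank two, or of a free Carnot group, locally unique on a dense set of times?
\end{prob}

\subsection{Structure of the paper}
In Section \ref{sec:ode} we introduce a continuous vector field on an algebraic cone in $\R^5$. Its zero solution can be left at any time along an arbitrarily small loop, which we call a \emph{bubble}. In Section \ref{sec:group} we associate with every solution a \emph{model curve} in a Euclidean space $\R^r$. The length of a model curve depends only on its endpoints, by the Pythagorean identity that also underlies \cite{FS}. Model curves annihilate finitely many polynomial one-forms, the \emph{constraints}, and these define the group $G$.

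Sections \ref{sec:weak} and \ref{sec:length} show that the zero solution gives a minimizing geodesic. We enforce each constraint by integrating it many times and then integrating the square of the result. Squared constraints go back to \cite{Mon,LS} and are the basis of \cite{notall,RSS}. Iterated signed primitives were used for this purpose in \cite{CLN2}, and Lemma \ref{lem:peak} is a variant of the peak estimate of that paper. Here the cone is singular along the whole geodesic, and the length inequality must allow for equality at all points and scales. We prove it by averaging a competitor at a scale slightly larger than the amount by which it backtracks.

Section \ref{sec:closing} makes the bubbles close up in $G$. Lifting from a polynomial structure to a Carnot group, as in \cite{RSS}, preserves minimality and branching. However, curves with the same endpoints usually lift to curves with different endpoints. Indeed, the group also records all translates of the constraints, and these tend to produce quantities that are positive on every bubble. We avoid this by using a new coordinate for each occurrence of each variable, multiplied by its own oscillating factor $e^{iax^2}$. The quantities recorded by $G$ then have independent first variations, and finitely many auxiliary bubbles cancel the effect of a given one.

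Theorems \ref{thm:main} and \ref{thm:cube} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:generic} in Section \ref{sec:generic}.

\section{Preliminaries on a singular differential equation}\label{sec:ode}

We write points of $\R^5=\C\times\R\times\C$ as $u=(A,R,D)$, and we set
\[
\e\ast u\ceq(\e^3A,\e^4R,\e^5D),\qquad \|u\|\ceq\max\{|A|^{1/3},|R|^{1/4},|D|^{1/5}\}.
\]
Consider the cone and the continuous vector field on it given by
\[
S\ceq\{(\rho^3e^{i\phi},\rho^4,\rho^5e^{i\phi})\mid\rho\ge0,\ \phi\in\R\},\qquad
V\ceq\big(3\rho^2e^{2i\phi},\ 4\rho^3\cos\phi,\ \rho^4(5\cos\phi+3i\sin\phi)e^{i\phi}\big).
\]
The independent variable is denoted by $x$. On $S\setminus\{0\}$, the equation $u'=V(u)$ reads
\begin{equation}\label{eq:polar}
\rho'=\cos\phi,\qquad\rho\,\phi'=3\sin\phi.
\end{equation}
We shall use the following polynomials on $\R^5$:
\begin{gather*}
F_1\ceq\bar AD-R^2,\qquad F_2\ceq RD-A^2\bar A,\qquad F_3\ceq D^2-A^2R,\\
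H_4\ceq R,\qquad B_4\ceq4\Re A,\qquad H_5\ceq AR,\qquad B_5\ceq3A^2+4A\Re A,\\
E\ceq9R+16(\Re A)^2+9R^2+16\Re A\,\Re D.
\end{gather*}
By direct substitution,
\begin{equation}\label{eq:identities}
F_1=F_2=F_3=0,\quad dF_1(V)=0,\quad dH_4(V)=B_4,\quad dH_5(V)=B_5,\quad |V|^2=E\qquad\text{on }S.
\end{equation}
The next lemma says that a position and a velocity that nearly satisfy the first relations in \eqref{eq:identities} cannot have a squared speed much smaller than $E$.

\begin{lemma}\label{lem:stability}
There is $C>0$ with the following property. Let $u,\pi\in\R^5$, with $0<\rho\ceq\|u\|\le1$, and set
\[
\e_0\ceq\sum_{k=1}^3|F_k(u)|,\qquad \e_1\ceq|d_uF_1(\pi)|+\sum_{k=4}^5|d_uH_k(\pi)-B_k(u)|.
\]
Then $E(u)\le C\rho^4$ and $E(u)-|\pi|^2\le C(\rho^{-6}\e_0+\rho^{-3}\e_1)$.
\end{lemma}

\begin{proof}
Let $F\ceq(F_1,F_2,F_3)$. We first check that $\{F=0\}=S$. Suppose $F(u)=0$. If $A=0$, then $R=0$ and $D=0$. If $A\ne0$, then $D=R^2/\bar A$ and $R^3=|A|^4$, so $u\in S$. Moreover, on $S\setminus\{0\}$ the differential of $F$ in the variables $(R,D)$ is injective. Indeed, the equations $\bar A\,\delta D=2R\,\delta R$ and $D\,\delta R+R\,\delta D=0$ give $3R^2\delta R=0$.

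All monomials of $E$ have weight at least $4$, hence $E(u)\le C\rho^4$. Put
\[
\tilde u\ceq\rho^{-1}\ast u,\qquad\tilde\pi\ceq(\rho^{-2}\pi_A,\rho^{-3}\pi_R,\rho^{-4}\pi_D),\qquad\eta_0\ceq\rho^{-10}\e_0,\qquad\eta_1\ceq\rho^{-7}\e_1.
\]
By homogeneity, the two errors of the pair $(\tilde u,\tilde\pi)$ are at most $\eta_0$ and $\eta_1$. We must show that $E(u)-|\pi|^2\le C\rho^4(\eta_0+\eta_1)$, so we may assume that $\eta_0$ is smaller than a fixed constant. By compactness of $\{\|\cdot\|=1\}$ and by the first paragraph, there is $\tilde u_*\in S$ with $|\tilde u-\tilde u_*|\le C\eta_0$, and $|A|$ and $R$ are bounded away from zero near these points.

The equations $dH_4=B_4$, $dH_5=B_5$, $dF_1=0$ form a triangular linear system in the unknowns $(\tilde\pi_R,\tilde\pi_A,\tilde\pi_D)$, with diagonal entries $1,R,\bar A$. Its solution at $\tilde u_*$ is $V(\tilde u_*)$. Hence $|\tilde\pi-V(\tilde u_*)|\le C(\eta_0+\eta_1)$. For $u_*\ceq\rho\ast\tilde u_*$ we obtain
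\[
|\pi-V(u_*)|\le C\rho^2(\eta_0+\eta_1),\qquad|V(u_*)|\le C\rho^2,\qquad|E(u)-E(u_*)|\le C\rho^4\eta_0.
\]
We conclude using $|\pi|^2\ge E(u_*)-2|V(u_*)|\,|\pi-V(u_*)|$.
\end{proof}

System \eqref{eq:polar} has the solution $\rho^3=\sin\phi$, $\phi'=3(\sin\phi)^{2/3}$, along which $\phi$ goes from $0$ to $\pi$ in finite time. We start it at $x=0$ and extend it by zero. This gives a compactly supported $C^1$ solution $U^+:\R\to S$ of $u'=V(u)$. Conjugating $A$ and $D$ gives a second solution $U^-$.

\begin{definition}
For $y\in\R$ and $t=\pm\e^4$ with $\e>0$, the \emph{bubble} of parameter $t$ starting at $y$ is
\[
U_{t,y}(x)\ceq\e\ast U^\pm\Big(\frac{x-y}\e\Big).
\]
We also set $U_{0,y}\ceq0$, and $\nu\ceq(i,0,0)\in\R^5$.
\end{definition}

A finite sum of bubbles with disjoint supports solves $u'=V(u)$. The $A$-component of $U_{t,y}$ runs along a circle through $0$, and the circles of different parameters meet only at $0$.

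\begin{lemma}\label{lem:bubble}
There is $c_0>0$ such that, for every $y\in\R$ and every smooth function $h(x,u)$ with $h(x,0)\equiv0$, the map $t\mapsto\int_\R h(x,U_{t,y}(x))\,dx$ is of class $C^1$ and its derivative at $t=0$ is $c_0\,\partial_\nu h(y,0)$.
\end{lemma}

\begin{proof}
Along $U^\pm$ we have $\int\Re A=\frac14\int R'=0$ and $\int\Im A=\pm c_0$, with $c_0>0$. The substitution $x=y+\e s$ turns the integral into $\e^4\chi_\pm(\e)$, where $\chi_\pm$ is smooth and $\chi_\pm(0)=\pm c_0\,\partial_\nu h(y,0)$. The derivative in $t$ is $\pm(\chi_\pm(\e)+\e\chi_\pm'(\e)/4)$, which tends to the stated value from both sides.
\end{proof}

\section{Construction of the group and reduction to \texorpdfstring{$\R^r$}{Rr}}\label{sec:group}

Let $u_1,\dots,u_5$ be orthonormal coordinates on $\R^5$ in which $\nu=(1,\dots,1)/\sqrt5$. We set
\[
v_0\ceq1,\qquad v_*\ceq x,\qquad v_k\ceq1+u_k\quad(1\le k\le5),\qquad e_a(x)\ceq e^{iax^2}\quad(a\in\R).
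\]
We work in a Euclidean space $\R^r$ with two real coordinates $x,X$ and finitely many complex coordinates $\xi_j$. Each $\xi_j$ has a \emph{type} $k(j)\in\{0,*,1,\dots,5\}$ and a \emph{frequency} $a_j\in\R$. On model curves we shall have
\begin{equation}\label{eq:subst}
\xi_j=e_{a_j}(x)\,v_{k(j)}.
\end{equation}
Coordinates of type $0$ or $*$ are called \emph{rigid}. Some of them are denoted by the letter $\beta$.

\subsection{Coordinates}
Let $n\in\{4,5\}$ and $\omega\in\R$. An \emph{$n$-array of frequency $\omega$} consists of one \emph{block} of $n$ new coordinates for each monomial $\mu$ of degree at most $4$ in $v_*,v_1,\dots,v_5$. The block has one coordinate of the corresponding type for each factor of $\mu$, counted with multiplicity. Its other coordinates have type $0$, and its $n$ frequencies add up to $\omega$. Given an array and a polynomial $P=\sum c_\mu\mu$ of degree at most $4$, we define
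\[
\wh P\ceq\sum_\mu c_\mu\prod_{j\in\text{block of }\mu}\xi_j.
\]
This polynomial is homogeneous of degree $n$, and \eqref{eq:subst} turns it into $e_\omega P$. A \emph{subproduct} is the product of the coordinates in a nonempty proper subset of a block. Its frequency is the sum of their frequencies.

The complex coordinates are the following.
\begin{enumerate}[(a)]
\item Six $4$-arrays of frequencies $\omega_1,\dots,\omega_6$, and two $5$-arrays of frequencies $\omega_4,\omega_5$.
\item For each unordered pair $\{j,j'\}$ of distinct indices of the same type $k\in\{1,\dots,5\}$, written in a fixed order, two \emph{tie coordinates} $\beta_{jj'},\beta'_{jj'}$ of type $0$. Their frequencies are $\omega_{jj'}-a_j$ and $\omega_{jj'}+a_{j'}$, where $\omega_{jj'}$ is a new parameter.
\item Coordinates $\beta,\beta_0$ of type $0$ and frequencies $\omega_6,\omega_0$, where $\omega_0$ is a new parameter, and coordinates $\beta_\pm$ of type $*$ and frequencies $\omega_6\pm\omega_0$.
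\item For each $\xi_j$ of type $*$, a coordinate $\beta_j^\flat$ of type $0$ and frequency $a_j$.
\end{enumerate}
By symmetry, each of the types $1,\dots,5$ occurs the same number $N\ge3$ of times. Let $N_*$ be the number of coordinates of type $*$.

\begin{lemma}\label{lem:freq}
Let $\mc A$ be the list formed by the frequencies of the subproducts, the frequencies of the tie coordinates, and the numbers $\omega_6$, $\omega_6\pm\omega_0$, $\omega_0$. The frequencies can be chosen so that the entries of $\mc A$ are nonzero and have distinct absolute values.
\end{lemma}

\begin{proof}
The admissible choices form a vector space: all the $\omega$'s are free, and the frequencies in a block are subject only to the condition on their sum. It is enough to check that no entry, and no sum or difference of two entries, vanishes identically on this space.

A combination of the frequencies in (a) whose coefficients are not constant on some block is nonzero, and it is not a combination of the $\omega$'s. Among sums and differences of the frequencies of two distinct subproducts, this leaves only the sum for two complementary subsets of one block, which is some $\omega_k$. A tie frequency contains a parameter $\omega_{jj'}$ that occurs in only one other entry. The sum of these two entries contains $2\omega_{jj'}$, and their difference is $\pm(a_j+a_{j'})$, which is nonzero by the previous case. Finally, $\omega_0$ occurs only in $\omega_6\pm\omega_0$ and $\omega_0$, and these three forms and $\omega_6$ are distinct up to sign.
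\end{proof}

We fix such a choice. Let $\mc H$ be the complex span of the functions $x^ke_\alpha(x)$, where $0\le k\le6$ and $\alpha$ or $-\alpha$ is in $\mc A$. Their Fourier transforms, as tempered distributions, are entire functions, namely polynomials times $e_{-1/(4\alpha)}$. In a finite-dimensional space of entire functions, the order of vanishing at $0$ of the nonzero elements is bounded. We may thus fix an integer $m\ge150$ such that
\begin{equation}\label{eq:m}
\text{no nonzero element of $\mc H$ has a Fourier transform vanishing to order at least $2m$ at $0$.}
\end{equation}

\subsection{Model curves and constraints}
Define the polynomial of degree $4$
\[
K(x,u)\ceq NE(u)+N_*+4x^2\sum_ja_j^2v_{k(j)}^2,
\]
where the sum runs over all complex coordinates.

\begin{definition}
Let $u:\R\to S$ be a $C^1$ solution of $u'=V(u)$. The \emph{model curve} $\G_u:\R\to\R^r$ is the curve parametrized by $x$ and given by \eqref{eq:subst} and by $X(x)=\frac12\int_0^xK(s,u(s))\,ds$.
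\end{definition}

Since the $v_k$ are real, we have $|\xi_j'|^2=(v_{k(j)}')^2+4a_j^2x^2v_{k(j)}^2$. Hence $|\xi'|^2=K=2X'$ by \eqref{eq:identities}, and $|\G_u'|^2=(1+X')^2$. In other words, denoting the length element by $ds$,
\begin{equation}\label{eq:pyth}
ds=dx+dX\qquad\text{along every model curve.}
\end{equation}

The \emph{constraints} are the following complex polynomial one-forms on $\R^r$:
\begin{align}
\Theta_k&\ceq\wh F_k\,dx&&(k=1,2,3),\label{eq:c1}\\
\Theta_k&\ceq d\wh H_k-(B_k+2i\omega_kxH_k)^{\wedge}\,dx&&(k=4,5),\label{eq:c2}\\
\Theta_6&\ceq\beta\,d(X+\Im\beta_0)-\big(\tfrac12\wh K+\omega_0\beta_++\omega_0\beta_-\big)\,dx,\label{eq:c3}\\
\Theta_{jj'}&\ceq(\beta_{jj'}\xi_j-\beta'_{jj'}\bar\xi_{j'})\,dx&&\text{(pairs as in (b))},\label{eq:c4}
\end{align}
together with the \emph{rigid constraints}
\begin{equation}\label{eq:c5}
d\xi_j-2ia_jx\xi_j\,dx\quad\text{if }k(j)=0,\qquad\qquad(\xi_j-x\beta_j^\flat)\,dx\quad\text{if }k(j)=*.
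\end{equation}
In $\Theta_k$ the hats refer to the arrays of frequency $\omega_k$: the $5$-array for $\wh H_k$, and the $4$-array otherwise. By \eqref{eq:identities} and \eqref{eq:subst}, every constraint vanishes along every model curve.

\subsection{The group}
For each constraint $\Theta$ we add to $\R^r$ new variables $P_1,\dots,P_m\in\C$ and $W\in\R$. Call $\mc M$ the resulting space. A Lipschitz curve in $\R^r$ is lifted to $\mc M$, from any initial values, by solving
\begin{equation}\label{eq:lift}
dP_1=\Theta,\qquad dP_{k+1}=P_k\,dx\quad(1\le k<m),\qquad dW=|P_m|^2dx.
\end{equation}
Give weight $1$ to the coordinates of $\R^r$, weight $k+4$ to $P_k$, and weight $2m+9$ to $W$. The lifts of the $r$ coordinate vector fields are polynomial and lower the weighted degree by at least one. They are therefore complete, and they generate a nilpotent Lie algebra of step at most $2m+9$. Hence the free Carnot group $\mathbb F$ of rank $r$ and step $2m+9$ acts on $\mc M$ on the right, in such a way that its horizontal curves issued from the identity induce the lifts \eqref{eq:lift}. Denoting its dilations by $\delta_\lambda$, we set
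\[
\mathbb K\ceq\{h\in\mathbb F\mid\delta_\lambda h\text{ acts trivially on }\mc M\text{ for all }\lambda>0\},\qquad G\ceq\mathbb F/\mathbb K.
\]
The subgroup $\mathbb K$ is closed, normal and invariant under dilations. So it is connected, and its Lie algebra is a graded ideal. This ideal does not meet the first layer, because $h\in\mathbb F$ translates $\R^r$ by its first-layer component. Thus $G$ is a Carnot group whose first layer is the Euclidean space $\R^r$. Horizontal curves of $G$ issued from the identity correspond to curves in $\R^r$ up to translation, and lengths are preserved. The next statement is immediate from the definition of $\mathbb K$.

\begin{proposition}\label{prop:reduction}
Let $\G,\tilde\G$ be Lipschitz curves in $\R^r$ with the same initial point. Their lifts to $G$ have the same endpoint if and only if, for all $\lambda>0$, all $c\in\R^r$ and all initial values of the variables $P_k,W$, the lifts of $\lambda\G+c$ and $\lambda\tilde\G+c$ to $\mc M$ have the same endpoint.
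\end{proposition}

Let $\G_0$ be the model curve of $u\equiv0$. For a small $T>0$, we define $\g:[0,L_0]\to G$ as the lift of $\G_0|_{[0,T]}$, parametrized by arc-length. It is real-analytic.

\section{A weak form of the constraints}\label{sec:weak}

\begin{definition}
A \emph{competitor} is a curve $\G:[0,L]\to\R^r$, parametrized by arc-length, such that $L\le L_0$, $\G(0)=\G_0(0)$, and its lift to $G$ ends at $\g(L_0)$. Its \emph{backtracking} is $b\ceq\int_0^L(\dot x)_-\,dt$.
\end{definition}

We extend a competitor to all of $\R$ by following $\G_0$ before $\G_0(0)$ and after $\G_0(T)$. We lift it to $\mc M$ with zero initial values. By Proposition \ref{prop:reduction}, all the variables $P_k$ and $W$ vanish outside $(0,L)$. We measure the deviation of $\G$ from $\G_0$ by
\[
w_j\ceq e_{-a_j}(x)\xi_j-x\quad\text{if }k(j)=*,\qquad\qquad w_j\ceq e_{-a_j}(x)\xi_j-1\quad\text{otherwise.}
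\]

\begin{notation}
In this section and in the next one, the constants in $\lesssim$ and $O(\cdot)$ depend only on the data of Section \ref{sec:group} and on the function $\psi_0$ fixed below. They do not depend on $T$ or on the competitor. We have $b\le L_0\lesssim T$ and $\sup|w|\lesssim T$. We always take $T$ so small that $L_0\le\frac12$ and $\sup|w|\le\frac18$. Integrals of one-forms are taken along $\G$.
\end{notation}

\begin{lemma}\label{lem:peak}
For every competitor, every constraint $\Theta$ and every $\varphi\in C^\infty(\R)$,
\[
\Big|\int\varphi(x)\,\Theta\Big|\lesssim b^{m-1}\sup_{[-1,1]}|\varphi^{(m)}|.
\]
\end{lemma}

\begin{proof}
Integrating by parts $m$ times gives $\int\varphi\,\Theta=(-1)^m\int\varphi^{(m)}P_m\,dx$. Hence it suffices to prove that
\[
\mu\ceq\max_{2\le k\le m}\ \max_t|P_k(t)|^{1/(k-1)}\lesssim b.
\]
Assume that $\mu>0$, and that the maximum is attained at the time $t_0$ and the index $k_0$. Let $\kappa\in(0,1)$ be a small constant to be fixed. We may assume $b\le\kappa\mu/4$. Choose $t_1>t_0$ with $\int_{t_0}^{t_1}|dx|=\kappa\mu$. Then $x-x(t_0)$ covers the interval $[0,\kappa\mu/2]$ during $[t_0,t_1]$. Since $|P_1|\lesssim1$, equations \eqref{eq:lift} give, on $[t_0,t_1]$,
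\[
P_m=\Pi(x-x(t_0))+O\big((\kappa\mu)^{m-1}\big),\qquad\Pi(y)\ceq\sum_{k=2}^mP_k(t_0)\frac{y^{m-k}}{(m-k)!}.
\]
By the equivalence of norms on polynomials of bounded degree, the quadratic mean of $\Pi$ on $[0,\kappa\mu/2]$ is $\gtrsim\mu^{k_0-1}(\kappa\mu)^{m-k_0}\ge\kappa^{m-2}\mu^{m-1}$. We fix $\kappa$ so small that this dominates the remainder. Then $\int|P_m|^2|dx|\gtrsim\mu^{2m-1}$. On the other hand, $W(L)=0$ gives
\[
\int|P_m|^2|dx|=2\int|P_m|^2(\dot x)_-\,dt\le2b\mu^{2m-2}.
\]
Thus $\mu\lesssim b$.
\end{proof}

Fix an even function $\psi_0\in C_c^\infty(-1,1)$ with $\psi_0\ge0$, $\int\psi_0=1$, and $\psi_0>0$ on $[-\frac12,\frac12]$. Let $\ell$ be a scale such that
\begin{equation}\label{eq:scale}
0<\ell\le\tfrac1{10},\qquad b\le\ell^{21/20}.
\end{equation}
For $x_0\in[-2,2]$ we set $\psi(x)\ceq\ell^{-1}\psi_0((x-x_0)/\ell)$, and we write $\av\alpha\ceq\int\psi(x)\,\alpha$ for a one-form or a measure $\alpha$ along $\G$. Since $x$ runs from $-\infty$ to $+\infty$,
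\begin{equation}\label{eq:averages}
\av{dx}=1,\qquad\av{(x-x_0)\,dx}=0,\qquad\av{|dx|}\le1+O(b/\ell)\lesssim1.
\end{equation}

\begin{corollary}\label{cor:weak}
Let $\chi$ be a fixed smooth function of $x$. For every constraint $\Theta$, both $\int\chi\psi\,\Theta$ and $\int\chi\psi'\,\Theta$ are $O(\ell^4)$. For every rigid coordinate $\xi_j$, both $\av{w_j\,dx}$ and $\av{dw_j}$ are $O(\ell^4)$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:peak} gives the bound $b^{m-1}\ell^{-m-2}\le\ell^{(m-61)/20}\le\ell^4$ for the first two integrals. Now let $\varphi$ be $\chi\psi$ or $\chi\psi'$, and let $\Phi$ be a bounded primitive of $\varphi$. If $k(j)=0$, the rigid constraint equals $e_{a_j}dw_j$. Hence $\int\varphi w_j\,dx=-\int\Phi\,dw_j=O(\ell^4)$, again by Lemma \ref{lem:peak}. If $k(j)=*$, the rigid constraint equals $e_{a_j}(w_j-xw^\flat_j)\,dx$, where $w_j^\flat$ is the deviation of $\beta_j^\flat$. So $\int\varphi w_j\,dx=O(\ell^4)$ by the previous case. Finally, $\av{dw_j}=-\int\psi'w_j\,dx$.
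\end{proof}

\section{Length estimates for competitors}\label{sec:length}

The goal of this section is the following result.

\begin{proposition}\label{prop:minimal}
If $T$ is small enough, then $\g$ is a minimizing geodesic of $G$.
\end{proposition}

Fix a competitor and a scale $\ell$ as in \eqref{eq:scale}. For $x_0\in[-2,2]$ we define the \emph{excess}, the \emph{mean tangent} and the \emph{defect} by
\[
\Exc\ceq\av{ds-dx-dX},\qquad\tau=(1,\tau_X,\tau_\xi)\ceq\av{d\G},\qquad
\mc D\ceq\av{ds}-|\tau|=\frac12\Big\langle\Big|\dot\G-\frac\tau{|\tau|}\Big|^2ds\Big\rangle.
\]
By \eqref{eq:pyth}, the excess vanishes for $|x_0|\ge\frac12+\ell$, and
\begin{equation}\label{eq:total}
\int_{-1}^1\Exc\,dx_0=L-L_0.
\end{equation}

We begin with a rough bound. The rigid constraint of $\beta_0$ gives $\av{d\beta_0}=O(1)$. The form $e_{-\omega_6}\Theta_6$ equals $(1+w_\beta)\,d(X+\Im\beta_0)$ plus a bounded multiple of $dx$, and $|w_\beta|\le\frac18$. By Corollary \ref{cor:weak} and \eqref{eq:averages}, it follows that $\av{dX}\le\frac14\av{ds}+O(1)$. Thus there is a constant $C_0\ge1$ such that
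\begin{equation}\label{eq:rough}
\Exc\ge\tfrac34\av{ds}-C_0.
\end{equation}
We set
\[
\mc Q\ceq\mc D+(\av{ds}-4C_0)_+,\qquad\mc Q^*(x_0)\ceq\mc Q(x_0)+\frac1\ell\int_{x_0-3\ell}^{x_0+3\ell}\mc Q(y)\,dy.
\]
In the next two lemmas we fix $x_0\in[-1,1]$ with $\mc Q^*(x_0)\le112C_0$. We use the coordinates $Z\ceq(x,X,w)$ on $\R^r$ and the notation
\[
Z^\circ\ceq\av{Z\,dx},\quad w^\circ\ceq\av{w\,dx},\quad p\ceq\av{dw},\qquad q\ceq\sqrt{\mc Q^*(x_0)}+\ell,\quad\Omega\ceq|p|+q.
\]
Note that $\ell\le q\le\Omega\lesssim1$.

\begin{lemma}\label{lem:taylor}
Let $f$ be a fixed smooth function of $Z$, let $Z_i$ be a component of $Z$, and let $h$ be a fixed smooth function of $w$. Then
\begin{align}
\av{f(Z)\,dx}&=f(Z^\circ)+O(\ell^2),&\av{f(Z)\,dZ_i}&=f(Z^\circ)\av{dZ_i}+O(\ell q),\label{eq:taylor1}\\
\av{h(w)\,dx}&=h(w^\circ)+O(\ell^2\Omega^2),&\av{d(h(w))}&=d_{w^\circ}h(p)+O(\ell\Omega q).\label{eq:taylor2}
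\end{align}
\end{lemma}

\begin{proof}
Let $I$ be the smallest interval containing all times at which $|x-x_0|\le\ell$. On $I$ we have $|x-x_0|\le\ell+b\le2\ell$. Divide $[x_0-2\ell,x_0+2\ell]$ into $16$ equal intervals, choose in each a point $y$ with $\mc Q(y)\le4\mc Q^*(x_0)$, and add $x_0$ to these points. The corresponding sets $I_y\ceq\{t\mid|x(t)-y|\le\ell/2\}$ cover $I$. By the definition of $\mc Q$,
\[
|I_y|\lesssim\ell,\qquad\int_{I_y}\Big|\dot\G-\frac{\tau(y)}{|\tau(y)|}\Big|^2dt\lesssim\ell q^2.
\]
The sets of two consecutive points overlap in measure at least $\ell/2$. Therefore all these unit vectors are within $O(q)$ of the one at $x_0$. Since $1\le|\tau|\lesssim1$ at $x_0$, we have $|\dot\G-\dot x\tau|\lesssim|\dot\G-\tau/|\tau||$. We deduce that
\[
|I|\lesssim\ell,\qquad\int_I|d\G-\tau\,dx|\lesssim\ell q.
\]

The differential of the change of coordinates $\G\mapsto Z$ varies by $O(\ell)$ on $I$. Hence $\int_I|dZ-\zeta\,dx|\lesssim\ell q$ for a constant vector $\zeta$, and averaging gives $\av{dZ}=\zeta+O(q)$. Thus the remainder $z\ceq Z-Z^\circ-(x-x_0)\av{dZ}$ satisfies $\int_I|dz|\lesssim\ell q$. By \eqref{eq:averages} we also have $\av{dz}=0$ and $\av{z\,dx}=0$, so $|z|\lesssim\ell q$ on $I$. In particular, $|w-w^\circ|\lesssim\ell\Omega$ on $I$.

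Since $\av{(w-w^\circ)\,dx}=0$, Taylor's formula gives the first estimate in \eqref{eq:taylor2}. For the second one, write $dw=p\,dx+dz_w$ to get
\[
\av{d(h(w))}=\av{d_wh(p)\,dx}+\av{(d_wh-d_{w^\circ}h)(dz_w)}=d_{w^\circ}h(p)+O(\ell^2\Omega^3)+O(\ell\Omega q),
\]
and note that $\ell\Omega^2\lesssim q$. The proof of \eqref{eq:taylor1} is the same, using $|Z-Z^\circ|\lesssim\ell$.
\end{proof}

\begin{lemma}\label{lem:deficit}
If $T$ is small enough, then $2\tau_X-|\tau_\xi|^2\lesssim\ell^{1/10}q^2+\ell^{11/10}$.
\end{lemma}

\begin{proof}
We divide each constraint by its oscillating factor and combine Corollary \ref{cor:weak} with Lemma \ref{lem:taylor}. The errors $O(\ell^4)$ are absorbed by the others, because $\ell\le q\le\Omega$. Recall that $w_j^\circ$ and $p_j$ are $O(\ell^4)$ for rigid coordinates.

After the division, each of the constraints \eqref{eq:c1} and \eqref{eq:c4} has the form $h(w)\,dx$. Testing it with $\psi$ and with $\psi'$, we get
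\begin{equation}\label{eq:holonomic}
h(w^\circ)=O(\ell^2\Omega^2),\qquad d_{w^\circ}h(p)=O(\ell\Omega q).
\end{equation}
For \eqref{eq:c4}, this says that $w_j^\circ=\overline{w_{j'}^\circ}+O(\ell^2\Omega^2)$ and $p_j=\overline{p_{j'}}+O(\ell\Omega q)$. Each type occurs at least three times. Hence there are \emph{real} vectors $u,\pi\in\R^5$, with $|u|\lesssim\sup|w|$, such that
\begin{equation}\label{eq:copies}
w_j^\circ=u_{k(j)}+O(\ell^2\Omega^2),\qquad p_j=\pi_{k(j)}+O(\ell\Omega q)\qquad\text{whenever }1\le k(j)\le5.
\end{equation}
For small $T$ we have $\rho\ceq\|u\|\le1$.

For \eqref{eq:c1}, estimates \eqref{eq:holonomic} and \eqref{eq:copies} give $F_k(u)=O(\ell^2\Omega^2)$ and $d_uF_1(\pi)=O(\ell\Omega q)$. For \eqref{eq:c2}, the function $h\ceq e_{-\omega_k}\wh H_k$ depends only on $w$, and
\[
e_{-\omega_k}\Theta_k=d(h(w))+f(Z)\,dx,\qquad f\ceq2i\omega_kxh-e_{-\omega_k}(B_k+2i\omega_kxH_k)^\wedge.
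\]
Here $f(Z^\circ)=-B_k(u)+O(\ell^2)$. Hence $d_uH_k(\pi)-B_k(u)=O(\ell\Omega q+\ell^2)$. In the notation of Lemma \ref{lem:stability}, we have shown that
\begin{equation}\label{eq:errors}
\e_0\lesssim\ell^2\Omega^2,\qquad\e_1\lesssim\ell\Omega q+\ell^2.
\end{equation}

Next we apply \eqref{eq:taylor1} to $e_{-\omega_6}\Theta_6$ and to the forms $d\xi_j$. Using \eqref{eq:copies} and the fact that $u$ and $\pi$ are real, we find
\[
2\tau_X=K(x_0,u)+O(\ell q),\qquad|\tau_\xi|^2=K(x_0,u)-NE(u)+N|\pi|^2+O(\ell q).
\]
Since $\ell q\le\ell^{1/10}q^2+\ell^{19/10}$, it remains to bound $E(u)-|\pi|^2$.

If $\rho\le\ell^{3/10}$, then $E(u)\lesssim\ell^{6/5}$ and we are done. We are also done if $|\pi|^2\ge E(u)$. In the remaining case $|\pi|\lesssim\rho^2$, so $\Omega\lesssim\rho^2+q$ by \eqref{eq:copies}. Then Lemma \ref{lem:stability} and \eqref{eq:errors} give
\begin{align*}
E(u)-|\pi|^2&\lesssim\ell^2\rho^{-2}+\ell^2\rho^{-6}q^2+\ell\rho^{-1}q+\ell\rho^{-3}q^2+\ell^2\rho^{-3}\\
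&\le\ell^{7/5}+\ell^{1/5}q^2+\ell^{7/10}q+\ell^{1/10}q^2+\ell^{11/10}.
\end{align*}
The inequality $\ell^{7/10}q\le\ell^{1/10}q^2+\ell^{13/10}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minimal}]
We must show that every competitor has $L\ge L_0$. We claim that, if $\ell$ is small, then
\begin{equation}\label{eq:pointwise}
\Exc\ge\tfrac14\mc Q-\tfrac1{56}\mc Q^*-O(\ell^{11/10})\qquad\text{on }[-1,1].
\end{equation}

\noindent\textsc{Case 1: $\av{ds}\ge4C_0$.} By \eqref{eq:rough}, $\Exc\ge\frac12\av{ds}\ge\frac14\mc Q$.

\noindent\textsc{Case 2: $\av{ds}<4C_0$ and $\mc Q^*>112C_0$.} Here $\mc Q\le4C_0$, so $\Exc\ge-C_0\ge\frac14\mc Q-\frac1{56}\mc Q^*$.

\noindent\textsc{Case 3: $\av{ds}<4C_0$ and $\mc Q^*\le112C_0$.} Here $\Exc=\mc Q+|\tau|-(1+\tau_X)$. Since $|\tau|\ge1$ and $|\tau|^2-(1+\tau_X)^2=|\tau_\xi|^2-2\tau_X$, we have $\Exc\ge\mc Q-(2\tau_X-|\tau_\xi|^2)_+$. Now \eqref{eq:pointwise} follows from Lemma \ref{lem:deficit} and $q^2\le2\mc Q^*+2\ell^2$.

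\smallskip
For $1\le|x_0|\le2$ the averages only involve the smooth curve $\G_0$. There $\av{ds}<4C_0$ by \eqref{eq:rough}, and so $\mc Q=\mc D=O(\ell^2)$. Therefore $\int_{-1}^1\mc Q^*\le7\int_{-1}^1\mc Q+O(\ell^2)$, and \eqref{eq:total} and \eqref{eq:pointwise} yield
\[
L-L_0\ge\frac18\int_{-1}^1\mc Q-O(\ell^{11/10}).
\]

We also have $\av{(\dot x)_-dt}\lesssim\mc Q$. Indeed, if $\av{ds}\le8C_0$, the $x$-component of $\tau/|\tau|$ is at least $1/(8C_0)$, so $\av{(\dot x)_-dt}\lesssim\mc D$. If $\av{ds}>8C_0$, then $\mc Q\ge\frac12\av{ds}$. Integrating in $x_0$ gives $b\lesssim\int_{-1}^1\mc Q$. Hence there are constants $c,C>0$ such that
\[
L-L_0\ge cb-C\ell^{11/10}
\]
for all small $\ell$ satisfying \eqref{eq:scale}. If $b=0$, we let $\ell\to0$. If $b>0$, we take $\ell=b^{20/21}$ and obtain $L-L_0\ge cb-Cb^{22/21}$. This is positive for small $T$, because $b\lesssim T$.
\end{proof}

\section{Closing the bubbles}\label{sec:closing}

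From now on $T$ is fixed as in Proposition \ref{prop:minimal}. We consider solutions $u$ that are finite sums of bubbles with disjoint supports contained in $[0,T]$. We say that $u$ \emph{closes} if the lift of $\G_u|_{[0,T]}$ to $G$ ends at $\g(L_0)$.

We substitute \eqref{eq:subst} into the subproducts, the tie coordinates, $\beta_\pm$ and $\wh K$. Let $\mc F$ be the finite set formed by the resulting functions of $(x,u)$, by their complex conjugates, and by the real function
\[
Y\ceq\tfrac12K+2\omega_0x\cos(\omega_0x^2).
\]
Along model curves, $d(X+\Im\beta_0)=Y\,dx$. We call $f\in\mc F$ \emph{mobile} if it depends on $u$, and we set $f^0\ceq f(\cdot,0)$. The following two properties hold.
\begin{enumerate}[(P1)]
\item The derivatives of order $0,1,2$ of the functions $f^0$, for $f\in\mc F$, belong to $\mc H\oplus\C[x]$. They are linearly independent modulo $\C[x]$.
\item If $f$ is mobile, then $\partial_\nu f(x,0)=n_f(x)e_{\alpha_f}(x)$, where $n_f$ is a nonzero polynomial of degree at most $4$. The real numbers $\alpha_f$ are distinct.
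\end{enumerate}
Indeed, for $f\neq Y$ the function $f^0$ is a nonzero polynomial of degree at most $4$ times some $e_\alpha$, while $Y^0=\omega_0x(e_{\omega_0}+e_{-\omega_0})$ modulo $\C[x]$. By Lemma \ref{lem:freq}, all these frequencies are distinct and nonzero. Differentiation raises the degree of the polynomial factor by one, and (P1) follows. For (P2), use that $\partial_\nu v_k=1/\sqrt5$ for $1\le k\le5$, that $\partial_\nu K(x,0)$ is a positive multiple of $x^2$, and that $\alpha_Y=0$.

Given $u$, we write $f(x)$ for $f(x,u(x))$, and we define
\[
\mu_k(f)\ceq\int_0^Tx^kf\,dx,\qquad J_n(f,h)\ceq\int_0^Th\,I_nf\,dx,\qquad I_nf(x)\ceq\int_0^T\frac{\operatorname{sgn}(x-y)(x-y)^{n-1}}{2\,(n-1)!}f(y)\,dy.
\]
On $[0,T]$ the function $I_nf$ is an $n$-th primitive of $f$, and $J_n(h,f)=(-1)^nJ_n(f,h)$. The \emph{basic functionals} of $u$ are:
\begin{itemize}
\item the moments $\mu_k(f)$, for $f$ mobile and $0\le k<2m$;
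\item for $n\in\{2m-2,2m-1,2m\}$, one $J_n(f,h)$ for each unordered pair of elements of $\mc F$ at least one of which is mobile, where $f=h$ is allowed only for even $n$.
\end{itemize}

\begin{lemma}\label{lem:closes}
If all basic functionals take the same value at $u$ and at $0$, then $u$ closes.
\end{lemma}

\begin{proof}
Call a quantity \emph{fixed} if it is the same for $u$ and for $0$. Then $\mu_k(f)$ and $J_n(f,h)$ are fixed for all $f,h\in\mc F$, with $k$ and $n$ as above. So are the values of each $f$ at $0$ and $T$. The point $\G_u(T)$ is fixed, because $u(T)=0$ and $\mu_0(Y)$ is fixed. We verify the criterion of Proposition \ref{prop:reduction}, one constraint at a time. Rigid constraints only involve coordinates that do not depend on $u$, so there is nothing to check for them.

Let $\Theta$ be any other constraint. We claim that along $\lambda\G_u+c$ we have $\Theta=\theta(x)\,dx$, where $\theta$ is a linear combination of $1$, of the functions $f\in\mc F$ and of their derivatives $f'$, with coefficients independent of $u$. The forms \eqref{eq:c1}, \eqref{eq:c2} and \eqref{eq:c4} are homogeneous, and they contain the coordinate $x$ only through $dx$. When we expand them, the terms not containing $c$ add up to a multiple of $\Theta$ along $\G_u$, which is zero. All the other terms have the required form. For \eqref{eq:c3} we use in addition that $\beta Y=\frac12\wh K+\omega_0\beta_++\omega_0\beta_-$ along $\G_u$. This proves the claim.

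Let $I^k$ denote $k$-fold integration from $0$. For $k\le2m$, the value $I^kf(T)$ is a combination of moments, so it is fixed. By \eqref{eq:lift}, the final values of $P_1,\dots,P_m$ are therefore fixed. Moreover, $P_m(x)$ is a fixed polynomial of degree less than $m$, plus a combination with fixed coefficients of the functions $I^mf$ and $I^{m-1}f$. Since $\mc F$ is closed under conjugation, the final value of $W$ is a fixed quantity plus a combination of the integrals $\int_0^TI^kf\,I^{k'}h\,dx$, with $k,k'\in\{m-1,m\}$. Integrating by parts, we see that such an integral equals $(-1)^{k'}J_{k+k'}(f,h)$ plus a bilinear expression in the moments of $f$ and $h$ of order less than $2m$. So it is fixed as well.
\end{proof}

Let $\mc L$ be a linear combination of the basic functionals. Expanding it at $u=0$, we get
\begin{equation}\label{eq:expansion}
\mc L(u)-\mc L(0)=\sum_{f\text{ mobile}}\int_0^T\Lambda_f\,(f-f^0)\,dx+\text{a combination of the }J_n(f-f^0,h-h^0),
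\end{equation}
where
\begin{equation}\label{eq:Lambda}
\Lambda_f=\sum_{k<2m}c_{f,k}\,x^k+\sum_{n=2m-2}^{2m}\ \sum_{h\in\mc F}c_{f,h,n}\,I_nh^0.
\end{equation}
Every coefficient of $\mc L$ appears among the $c_{f,k}$ and $c_{f,h,n}$, up to a factor $\pm1$ or $2$. The functions $\Lambda_f$ extend from $[0,T]$ to entire functions, and we keep the same notation for the extensions. The \emph{first variation} of $\mc L$ is
\[
\dot{\mc L}\ceq\sum_{f\text{ mobile}}n_f\,e_{\alpha_f}\,\Lambda_f.
\]

\begin{lemma}\label{lem:independence}
If $\dot{\mc L}$ vanishes on a nontrivial interval, then all the coefficients of $\mc L$ are zero.
\end{lemma}

\begin{proof}
By analyticity, $\dot{\mc L}=0$ on $\R$. By \eqref{eq:Lambda} and (P1), the derivative $\Lambda_f^{(2m)}$ is the sum of a polynomial and of some $\varphi_f\in\mc H$.

Every $\varphi\in\mc H$ has $2m$-th primitives $\Lambda^\pm$ such that $\Lambda^\pm=O(|x|^{6-2m})$ as $x\to\pm\infty$. To see this, let $\varphi=x^ke_\alpha$ with $k\le6$ and $\alpha\ne0$. The operator $\varrho\mapsto e_{-\alpha}(\varrho e_\alpha)'=2i\alpha x\varrho+\varrho'$ raises the degree of a Laurent polynomial by exactly one. Solving term by term, we find a Laurent polynomial $\varrho$ of degree $k-2m$ such that $(\varrho e_\alpha)^{(2m)}=\varphi+O(|x|^{-4m})$ at infinity. The remainder can then be integrated $2m$ times from $\pm\infty$.

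Hence $\Lambda_f=\Lambda_f^\pm+\Pi_f^\pm$, where $\Lambda_f^\pm$ are such primitives of $\varphi_f$ and $\Pi_f^\pm$ are polynomials. From $\dot{\mc L}=0$ and $\deg n_f\le4$, we get
\[
\sum_fn_f\,\Pi_f^\pm\,e_{\alpha_f}\longrightarrow0\qquad\text{as }x\to\pm\infty.
\]
The $\alpha_f$ are distinct, and a nonzero exponential sum in $x^2$ with real frequencies does not tend to zero. Looking at the highest power of $x$, we conclude that all the $\Pi_f^\pm$ vanish.

It follows that $\Lambda_f\in L^1(\R)$ and $\Lambda_f^{(2m)}=\varphi_f$. So the Fourier transform of $\varphi_f$ vanishes to order at least $2m$ at $0$, and $\varphi_f=0$ by \eqref{eq:m}. By (P1), all the $c_{f,h,n}$ are zero. Then $\Lambda_f$ is an integrable polynomial, and the $c_{f,k}$ are zero too.
\end{proof}

\begin{proposition}\label{prop:closing}
Let $0\le y_0<y_*\le T$. There exist $\delta>0$, points $y_0<y_1<\dots<y_d<y_*$, and $C^1$ functions $t_1,\dots,t_d:[0,\delta]\to\R$ vanishing at $0$, with the following property. For every $t_0\in[0,\delta]$, the bubbles in
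\begin{equation}\label{eq:family}
u=U_{t_0,y_0}+\sum_{i=1}^dU_{t_i(t_0),y_i}
\end{equation}
have disjoint supports contained in $[y_0,y_*]$, and $u$ closes.
\end{proposition}

\begin{proof}
Conjugation permutes the basic functionals up to sign. Hence the space of their linear combinations has a basis $\mc L_1,\dots,\mc L_d$ of real-valued functionals. By Lemma \ref{lem:independence}, the functions $\dot{\mc L}_1,\dots,\dot{\mc L}_d$ are linearly independent on $(y_0,y_*)$. We choose $y_1<\dots<y_d$ in this interval so that the matrix $(\dot{\mc L}_l(y_i))_{l,i=1}^d$ is invertible. For small $(t_0,\dots,t_d)\in\R^{d+1}$, the bubbles $U_{t_i,y_i}$ have disjoint supports in $[y_0,y_*]$, and we define
\[
\Psi_l(t_0,\dots,t_d)\ceq\mc L_l\Big(\sum_{i=0}^dU_{t_i,y_i}\Big)-\mc L_l(0).
\]

We claim that $\Psi$ is of class $C^1$ near $0$, with $\partial_{t_i}\Psi_l(0)=c_0\,\dot{\mc L}_l(y_i)$. The first sum in \eqref{eq:expansion} splits over the bubbles, and Lemma \ref{lem:bubble} shows that it is $C^1$ with this derivative. The terms $J_n(f-f^0,h-h^0)$ split over pairs of bubbles. For two different bubbles the kernel is a polynomial on the product of the supports. So the contribution is a finite sum of products of two $C^1$ functions vanishing at $0$. For a bubble of size $\e=|t_i|^{1/4}$ paired with itself, rescaling shows that for each sign of $t_i$ the contribution is $\e^{n+7}$ times a smooth function of $\e$. In both cases it is $C^1$, with zero differential at the origin. This proves the claim.

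By the implicit function theorem, the equation $\Psi=0$ determines $t_1,\dots,t_d$ as $C^1$ functions of $t_0$ near $0$. We conclude by Lemma \ref{lem:closes}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:minimal}, the real-analytic curve $\g$ is a minimizing geodesic of the Carnot group $G$. Given $s<t$, let $y_0<y_*$ be the values of $x$ along $\g$ at these times. For $\sigma\in[0,1]$, let $u_\sigma$ be the solution \eqref{eq:family} with $t_0=\sigma\delta$. Let $\g_\sigma$ be the lift of $\G_{u_\sigma}|_{[0,T]}$ to $G$, parametrized by arc-length. Then $\g_0=\g$, and the family is continuous because $\sigma\mapsto u_\sigma$ is continuous in $C^1$.

Since $u_\sigma$ closes, $\g_\sigma$ has the same endpoints as $\g$. By \eqref{eq:pyth} it also has the same length, so it is a minimizing geodesic. The curves $\G_{u_\sigma}$ and $\G_0$ have the same derivative for $x\notin(y_0,y_*)$. Hence $\g_\sigma$ and $\g$ have the same controls on $[0,s]$ and on $[t,L_0]$, and they coincide there. This proves (i).

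For $\sigma\ne\sigma'$, the solutions $u_\sigma$ and $u_{\sigma'}$ differ immediately to the right of $y_0$. By \eqref{eq:subst} so do their model curves, which are graphs over $x$. This proves (ii). In particular, no arc of $\g$ is the only minimizing geodesic between its endpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Choose pairwise disjoint nontrivial intervals $[s_k,t_k]\subset[s,t]$, for $k\in\N$, and let $(\g^k_\sigma)$ be the family that Theorem \ref{thm:main} associates with $[s_k,t_k]$. Given $(\sigma_k)\in[0,1]^\N$, replace $\g$ on each $[s_k,t_k]$ by $\g^k_{\sigma_k}$. Finitely many replacements yield a minimizing geodesic, and the $k$-th one moves the curve by at most $t_k-s_k$, which tends to zero. So the resulting curve is a uniform limit of minimizing geodesics, hence a minimizing geodesic, and it depends continuously on $(\sigma_k)$. By (ii), this dependence is injective. Since $[0,1]^\N$ is compact, restricting to $[s,t]$ gives an embedding into $\Geo(\g(s),\g(t))$.
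\end{proof}

\section{Proof of Theorem \ref{thm:generic}}\label{sec:generic}

We use the following theorem of Sussmann \cite{Sus}: in a real-analytic sub-Riemannian manifold, every length-minimizer parametrized by arc-length is real-analytic on an open dense subset of its domain.

Since $M$ is complete, $\Geo(p,q)$ is a nonempty compact metric space. Cover $M$ by the interiors of countably many compact sets $K_i$, each contained in the domain of a real-analytic chart $\varphi_i$. Let $J'\subset[0,d(p,q)]$ be a nontrivial closed interval with rational endpoints, and let $i,k\in\N$. Denote by $\mc C(J',i,k)$ the set of all $\eta\in\Geo(p,q)$ such that $\eta(J')\subset K_i$ and $\varphi_i\circ\eta$ is smooth on $J'$, with
\[
\sup_{J'}|(\varphi_i\circ\eta)^{(n)}|\le k^{n+1}n!\qquad\text{for all }n\ge0.
\]
These sets are closed by the Ascoli--Arzel\`a theorem, and their elements are real-analytic on $J'$.

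Fix a nonempty open interval $J\subset[0,d(p,q)]$ with rational endpoints. By Sussmann's theorem, the countably many sets $\mc C(J',i,k)$ with $J'\subset J$ cover $\Geo(p,q)$. By Baire's theorem, the union $\mc O_J$ of their interiors is open and dense.

Let $\eta$ be an interior point of one of these sets, and let $[s,t]$ be a short interval in the interior of $J'$. Replace $\eta|_{[s,t]}$ by any minimizing geodesic with the same endpoints. The new curve belongs to $\Geo(p,q)$ and is within distance $t-s$ of $\eta$. If $t-s$ is small enough, it therefore lies in $\mc C(J',i,k)$, and so it is real-analytic on $J'$. As it agrees with $\eta$ on $J'\setminus[s,t]$, it equals $\eta$. Thus $\eta$ is locally unique at all interior times of $J'$.

The intersection of the sets $\mc O_J$ over all such $J$ is residual. Each of its elements is locally unique on a nonempty open subset of every $J$, hence on an open dense set of times. \qed

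\end{document}
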